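# Finding Lowest Common Ancestors in DAGs in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the AP-LCA problem, the input is a directed acyclic graph (DAG) on $n$ vertices, and the output is a lowest common ancestor (LCA) of every pair of vertices that has one. The problem is at least as hard as Boolean matrix multiplication (BMM), and it has been open since 2001 whether it is any harder. The fastest known algorithm [Grandoni et al. SODA'21] takes $O(n^{2.367})$ time with the latest bounds for matrix multiplication, whose exponent is now known to satisfy $\omega\le 9/4$.

We close this gap with the following results.

- AP-LCA has a deterministic $\tilde O(n^\omega)$ time algorithm, and so can be solved in $n^{9/4+o(1)}$ time.
- Under randomized reductions, AP-LCA and BMM have the same complexity up to polylogarithmic factors. In particular, the higher lower bounds for AP-LCA sought by [Mathialagan, Vassilevska Williams and Xu ICALP'22] would have to hold for BMM itself.
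- For every constant $k\ge4$, an LCA of every $k$-tuple of vertices can be found in $n^{k+o(1)}$ time. This nearly matches the output size and improves the $\tilde O(n^{k+1/2})$ bound of [Yuster TCS'08].

## 1 Introduction

A vertex $w$ of a DAG is a *common ancestor* of $u$ and $v$ if it can reach both. It is a *lowest* common ancestor if it can reach no other common ancestor of $u$ and $v$. A pair may have many LCAs, and AP-LCA asks for any one of them for each pair.

LCAs in DAGs are used, for example, to resolve multiple inheritance [1] and to analyze phylogenetic networks [8]. In trees, LCA queries take constant time after linear preprocessing [11]. In DAGs, even deciding which pairs have a common ancestor is as hard as BMM [4, 6]. The natural target for AP-LCA is therefore $\tilde O(n^\omega)$ time, where $\omega$ is the exponent of matrix multiplication.

Bender, Farach-Colton, Pemmasani, Skiena and Sumazin [4] obtained the exponent $(3+\omega)/2$. Kowaluk and Lingas [13] and Czumaj, Kowaluk and Lingas [6] improved it by computing the topologically last common ancestor of each pair, which is a Max-Witness product. Grandoni, Italiano, Łukasiewicz, Parotsidis and Uznański [10] went below $n^{2.5}$ by covering the DAG with chains and antichains. Their bound was $O(n^{2.447})$, and it would be $\tilde O(n^{7/3})$ even with quadratic time matrix multiplication.

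Recently, OpenAI [17] proved $\omega\le9/4$. Uznański [19] extended this result to rectangular products and noted that the exponent of [10] becomes $(3+\sqrt3)/2\approx2.366$. Thus the polynomial gap between AP-LCA and BMM has remained.

Matrix multiplication time has been achieved in special cases: for DAGs of small depth [6], for pairs with a unique LCA [14], and for pairs with at most two LCAs [15]. Yuster [20] achieved it for junctions, a relaxation of LCAs. Other algorithms are fast when the DAG or its transitive reduction is sparse [6, 7, 12].

Mathialagan, Vassilevska Williams and Xu [15] showed that *verifying* a given candidate LCA for each pair is at least as hard as Max-Witness. They left open whether AP-LCA can be solved in matrix multiplication time, and proposed looking for higher lower bounds in DAGs with many layers.

We study three questions:

1. Can AP-LCA be solved in $\tilde O(n^\omega)$ time in all DAGs?
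2. Would every faster algorithm for BMM, algebraic or not, give an equally fast algorithm for AP-LCA?
3. For tuples of more than two vertices, does finding an LCA cost more than the matrix product that detects a common ancestor?

Up to polylogarithmic factors, we answer the first two questions positively and the third negatively.

### 1.1 Our results

**Finding an LCA for every pair.** Our main result is the following. Table 1 compares it with earlier work.

**Theorem 1.** *AP-LCA can be solved deterministically in $\tilde O(n^\omega)$ time.*

| Algorithm | Exponent | Value from [17, 19] |
|---|---|---|
| Bender et al. [4] | $(3+\omega)/2$ | $2.625$ |
| Czumaj et al. [6] | $2+x$, where $\omega(1,x,1)=1+2x$ | $2.5$ |
| Grandoni et al. [10] | $1+2x$, where $\omega(1,x,1)=3x$ | $2.367$ |
| **Theorem 1** | $\omega$ | $\mathbf{2.25}$ |

*Table 1. Exponents for AP-LCA. Here $\omega(a,b,c)$ is the exponent for the product of an $n^a\times n^b$ and an $n^b\times n^c$ matrix.*

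The algorithm uses square matrix multiplication as a black box. Its proof does not depend on [17, 19], which only supply the numerical value. We have not tried to optimize the polylogarithmic factor.

**Equivalence with BMM.** If we allow randomness, Boolean products are enough.

**Theorem 2.** *Suppose that BMM can be solved in $T(n)\ge n^2$ time, where $T(n)/n^2$ is nondecreasing. Then AP-LCA can be solved in $\tilde O(T(n))$ time with high probability. If the BMM algorithm never errs, then the AP-LCA algorithm is Las Vegas.*

The known reduction in the other direction produces DAGs with two layers. Hence deep DAGs are no harder than two-layer ones, up to polylogarithmic factors. This settles Open Problems 2 and 3 of [15] for the case of one LCA per pair.

**Finding an LCA for every tuple.** Yuster [20] showed that an LCA of every set of $k\ge4$ vertices can be found in $\tilde O(n^{k+1/2})$ total time. A simple special case of our method removes the factor $\sqrt n$.

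**Theorem 3.** *For every constant $k\ge3$, $k$-Wise-LCA can be solved deterministically in $\tilde O(n^{\omega(\lceil k/2\rceil,1,\lfloor k/2\rfloor)})$ time. This is at most $n^{25/8+o(1)}$ for $k=3$, and $n^{k+o(1)}$ for $k\ge4$.*

**Techniques.** We color the ancestors of each vertex $u$ with polylogarithmically many colors, so that the color never increases along a path towards $u$. Two objects stay fixed along a monochromatic path. One is a *proxy*, a vertex lying between the path and $u$. The other is a *cell*, a set of ancestors of $u$ that contains the path.

Below a common ancestor of least color, the color of a common ancestor cannot change any more. This lets us replace $u$ by a cell $C$ and $v$ by a proxy $x$. What remains is to find, below a given vertex $y$, a lowest vertex among the ancestors of $x$ in $C$. For a fixed $C$, matrix products with inner dimension $|C|$ do this for many $x$ and all $y$ at once.

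The difficulty is to bound the total size of these products. Cells of size up to $a$ are attached to only $\tilde O(n/a)$ proxies and are shared between different vertices $u$, so their total size is $\tilde O(n^2/a)$. An isolation step ensures that only $\tilde O(n^2/a)$ distinct pairs $(C,x)$ involve these cells. Each cell vertex and each pair costs about $a^{\omega-1}$, for a total of $\tilde O(n^2a^{\omega-2})\le\tilde O(n^\omega)$.

Several ingredients are known. Isolating witnesses by sampling appears in Seidel's work [18], and our derandomization follows Alon and Naor [3]. Labeling vertices by their reachability to or from sampled vertices is used by Cohen [5] and by Fleischer, Hendrickson and Pınar [9]. Eckhardt, Mühling and Nowak [7] used matrix multiplication to list all LCAs of all pairs, and Lemma 9 is a local version of that computation. The new parts are the decomposition in Section 5 and its use in Section 6.

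### 1.2 Paper Organization

Section 2 fixes notation, and Section 3 gives three subroutines for witnesses of matrix products. Section 4 proves Theorem 3, which also serves as a warm-up. Section 5 constructs the colors, proxies and cells. Section 6 proves Theorems 1 and 2, and Section 7 lists open problems.

## 2 Preliminaries

### 2.1 Notation

The input is a DAG $G=(V,E)$ with $V=\{0,\dots,n-1\}$ and $n\ge2$. Let $\ell=\lceil\log_2n\rceil$. We also view vertices as $\ell$-bit strings. We work on a word RAM with $O(\log n)$-bit words. The notation $\tilde O$ hides factors polylogarithmic in $n$, even in subroutines that work on smaller matrices.

We write $y\leadsto u$ if there is a path, possibly empty, from $y$ to $u$. Let
$$\mathsf{Anc}(u)=\{y: y\leadsto u\},\qquad \mathsf{Desc}(y)=\{u:y\leadsto u\},\qquad \mathsf{CA}(u,v)=\mathsf{Anc}(u)\cap\mathsf{Anc}(v).$$
For a tuple $\bar u$ of vertices, $\mathsf{Anc}(\bar u)$ is the set of vertices that reach all of its entries.

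A vertex $w\in S$ is *lowest in $S$* if it reaches no other vertex of $S$. Since $G$ is acyclic, every vertex of $S$ reaches a lowest vertex of $S$.

### 2.2 Variants of AP-LCA

**Definition 4 (AP-LCA).** For each $u,v\in V$, output a lowest vertex of $\mathsf{CA}(u,v)$, or report that this set is empty.

**Definition 5 ($k$-Wise-LCA).** For each $\bar u\in V^k$, output a lowest vertex of $\mathsf{Anc}(\bar u)$, or report that this set is empty.

### 2.3 Matrix Multiplication and Small-Bias Spaces

We treat two settings together.

- In the **integer setting**, $M(p,m,q)$ bounds the time of a deterministic algorithm for the integer product of a $p\times m$ and an $m\times q$ matrix with entries in $\{0,1\}$. All our algorithms are then deterministic.
- In the **Boolean setting**, $M(p,m,q)$ bounds the time for the Boolean product. Our algorithms are then randomized, and their guarantees hold with probability $1-n^{-c}$ for any desired constant $c$. If the multiplication algorithm has bounded error, we repeat it $O(\log n)$ times and take majorities.

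Write $M(m)=M(m,m,m)$. We assume that $M(p,m,q)=\Omega(pm+mq+pq)$ and that $M(m)/m^2$ is nondecreasing. By splitting into square blocks, for $m\le n$ we may take
$$M(h,m,m)=O\big(\lceil h/m\rceil\, M(m)\big)=O\Big((h+m)\cdot m\cdot\frac{M(n)}{n^2}\Big).\tag{1}$$

In the integer setting we can take $M(m)=O(m^{\omega+\varepsilon})$ for any $\varepsilon>0$. As is customary, we omit this $\varepsilon$ from bounds stated in terms of matrix multiplication exponents.

We always begin by computing the transitive closure of $G$ by repeated squaring, in $\tilde O(M(n))$ time. Afterwards, testing $y\leadsto u$ takes constant time.

The derandomization uses the following fact.

**Fact 6 ([2, 16]).** *Given $\ell$ and $0<\eta<1$, one can deterministically construct in $\mathrm{poly}(\ell/\eta)$ time a multiset $\Xi\subseteq\{0,1\}^\ell$ such that $\big|\mathbb E_{\xi\in\Xi}(-1)^{\langle\xi,w\rangle}\big|\le\eta$ for every nonzero $w\in\{0,1\}^\ell$.*

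## 3 Algorithms for Witnesses

A *$(p,m,q)$-system* consists of a set $U\subseteq V$ of size $m$ and subsets $A_1,\dots,A_p,B_1,\dots,B_q\subseteq U$, where $p,q\le n^{O(1)}$. Its *witness sets* are the nonempty intersections $A_a\cap B_b$, indexed by the pairs $(a,b)$.

For any $R\subseteq U$, one Boolean product tells us which witness sets meet $R$. One integer product gives the sizes of their intersections with $R$.

The first lemma isolates an element of every witness set. We need large witness sets to be isolated by small sets, so we include a proof.

**Lemma 7 (Isolation).** *Let $\lambda=32\ell^3$. Given a $(p,m,q)$-system, in $\tilde O(M(p,m,q))$ time we can compute a list $\mathcal R$ of $\tilde O(1)$ subsets of $U$ with the following property. For every witness set $W$, some $R\in\mathcal R$ satisfies*
$$|W\cap R|=1\qquad\text{and}\qquad |R|\le\lambda m/|W|.$$
*In the same time we can compute $\min(|W\cap R|,2)$ for all $W$ and all $R\in\mathcal R$, and the element of $W\cap R$ whenever it is unique.*

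*Proof.* We start with the last statement. Fix $R$. For each bit position and each bit value, one Boolean product tells us which sets $W\cap R$ contain a vertex with that value at that position. The set $W\cap R$ is empty exactly when all answers are negative. It has at least two elements exactly when both values occur at some position. Otherwise the answers spell out its only element.

It remains to construct $\mathcal R$.

**Boolean setting.** For each $t=0,\dots,\ell$, take $O(\log n)$ random subsets of $U$, each containing every element independently with probability $\rho=2^{-t-2}$.

Suppose that $2^t\le|W|<2^{t+1}$, so that $\rho|W|\in[1/4,1/2)$. One such subset $R$ has $|W\cap R|=1$ with probability at least $\rho|W|(1-\rho|W|)\ge1/8$. It has $|R|>16\rho m$ with probability at most $1/16$, and $16\rho m<8m/|W|$. So $R$ satisfies both conditions with probability at least $1/16$. A union bound over the witness sets finishes this case.

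**Integer setting.** Let $s=16\ell^3$, and take $\Xi$ from Fact 6 with $\eta=1/s$. For $\xi\in\Xi$ put $\chi_\xi(w)=(-1)^{\langle\xi,w\rangle}$. For every $Y\subseteq V$ with $|Y|\ge s$,
$$\mathbb E_\xi\Big(\sum_{w\in Y}\chi_\xi(w)\Big)^2\le|Y|+\frac{|Y|^2}{s}\le\frac{2|Y|^2}{s}.$$
Say that $\xi$ *balances* $Y$ if $|\sum_{w\in Y}\chi_\xi(w)|\le|Y|/(2\ell)$. By Markov's inequality, at most a fraction $8\ell^2/s=1/(2\ell)$ of $\Xi$ fails to balance $Y$.

We proceed in rounds. A round starts with $P_0=U$, and all witness sets not settled in earlier rounds are *live*. For $t=0,\dots,\ell$, do the following.

1. Declare every live $W$ with $|W\cap P_t|<s$ *settled*. It is no longer live. If no live set remains, end the round.
2. Find $\xi\in\Xi$ that balances $W\cap P_t$ for all but a $1/(2\ell)$ fraction of the live sets $W$. Such a $\xi$ exists by averaging. The exceptional sets stop being live for this round.
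3. Split $P_t$ according to the sign of $\chi_\xi$, and let $P_{t+1}$ be the smaller part.

Trying every $\xi$ takes $\tilde O(1)$ integer products.

We have $|P_t|\le m/2^t$. In particular $|P_\ell|\le1<s$, so the round ends in step 1 by the time $t=\ell$. Step 2 is therefore executed at most $\ell$ times, and the round settles at least half of the sets that were live at its start. After $O(\log n)$ rounds, all witness sets are settled.

If $W$ is settled at time $t$ of some round, then
$$s>|W\cap P_t|\ge\Big(1-\frac1{2\ell}\Big)^t\,\frac{|W|}{2^t}\ge\frac{|W|}{2^{t+1}}>0.$$
Hence $|P_t|\le m/2^t<2sm/|W|=\lambda m/|W|$.

Fix $w\in W\cap P_t$. There are fewer than $s$ other vertices $w'\in W\cap P_t$, and each difference $w-w'$ has at most $\ell$ prime divisors. So one of the first $s\ell$ primes divides none of these differences.

Let $\mathcal R$ consist of the sets $\{w\in P_t:w\equiv j\pmod\pi\}$, over all rounds, all $t$, the first $s\ell$ primes $\pi$, and all residues $j$. This list has $\tilde O(1)$ sets and the required property. ∎

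Next we choose one witness from each set, so that along any chain of nested sets the choice changes only a few times.

**Lemma 8 (Ranked witnesses).** *Given a $(p,m,q)$-system, in $\tilde O(M(p,m,q))$ time we can assign to each witness set $W$ a representative $\mathrm{rep}(W)\in W$ and a positive integer $\mathrm{rank}(W)\le\tilde O(1)$ with the following property. If $W\subseteq W'$ are witness sets, then $\mathrm{rank}(W)\le\mathrm{rank}(W')$, and equality implies $\mathrm{rep}(W)=\mathrm{rep}(W')$.*

*Proof.* Take $\mathcal R$ from Lemma 7 and define
$$\mathrm{rank}(W)=\sum_{R\in\mathcal R}\min(|W\cap R|,2).$$
Let $\mathrm{rep}(W)$ be the element of $W\cap R$ for the first $R\in\mathcal R$ with $|W\cap R|=1$.

If $W\subseteq W'$, each term of the sum for $W$ is at most the corresponding term for $W'$. If the ranks are equal, then all terms are equal, so both representatives come from the same $R$. The singletons $W\cap R\subseteq W'\cap R$ then coincide. ∎

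The last subroutine moves from a vertex of a set to a lowest vertex of that set.

**Lemma 9 (Descent).** *Let $C\subseteq V$ and $S_1,\dots,S_h\subseteq C$, where $h\le n^{O(1)}$. In $\tilde O(M(h,|C|,|C|))$ time we can compute, for all $j$ and all $y\in S_j$, a lowest vertex $\mathrm{low}(S_j,y)$ of $S_j$ that is reachable from $y$.*

*Proof.* One Boolean product determines, for all $j$ and all $w\in C$, whether $S_j$ meets $(C\cap\mathsf{Desc}(w))\setminus\{w\}$. This gives the set $L_j$ of lowest vertices of each $S_j$.

Apply Lemma 8 to the sets $L_j$ and the sets $C\cap\mathsf{Desc}(y)$ for $y\in C$. If $y\in S_j$, then $L_j\cap\mathsf{Desc}(y)$ is nonempty, and we return its representative. ∎

## 4 An Algorithm for $k$-Wise-LCA

Ranked witnesses let us replace each half of a tuple by a single vertex. For $k\ge3$ there is then enough time to apply Lemma 9 to all pairs of vertices.

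**Theorem 3 (restated).** *For every constant $k\ge3$, $k$-Wise-LCA can be solved deterministically in $\tilde O(n^{\omega(\lceil k/2\rceil,1,\lfloor k/2\rfloor)})$ time. This is at most $n^{25/8+o(1)}$ for $k=3$, and $n^{k+o(1)}$ for $k\ge4$.*

*Proof.* We work in the integer setting. Apply Lemma 8 to the intersections $\mathsf{Anc}(\bar u)\cap\mathsf{Desc}(y)$, where $y\in V$ and $\bar u$ ranges over the tuples of length $\lceil k/2\rceil$ or $\lfloor k/2\rfloor$. For $y\in\mathsf{Anc}(\bar u)$, this intersection contains $y$. Denote its rank by $r(\bar u,y)$ and its representative by $x(\bar u,y)$.

Also apply Lemma 9 with $C=V$ to the $n^2$ sets $\mathsf{CA}(x,x')$.

Write each $k$-tuple as $(\bar u,\bar v)$, with parts of length $\lceil k/2\rceil$ and $\lfloor k/2\rfloor$. For each of the $\tilde O(1)$ pairs of ranks $(\alpha,\beta)$, use Lemma 8 to find an element of every nonempty intersection
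$$\{y\in\mathsf{Anc}(\bar u):r(\bar u,y)=\alpha\}\cap\{y\in\mathsf{Anc}(\bar v):r(\bar v,y)=\beta\}.$$
For each tuple, this tells us whether $S=\mathsf{Anc}(\bar u)\cap\mathsf{Anc}(\bar v)$ is empty. If it is not, we obtain a vertex $y\in S$ minimizing $r(\bar u,y)+r(\bar v,y)$. Put $x=x(\bar u,y)$ and $x'=x(\bar v,y)$, and output
$$w=\mathrm{low}(\mathsf{CA}(x,x'),y).$$
This is defined because $y$ reaches $x$ and $x'$.

Since $x\in\mathsf{Anc}(\bar u)$ and $x'\in\mathsf{Anc}(\bar v)$, we have $w\in S$. Suppose that $w\leadsto y'$ for some $y'\in S$. Then $\mathsf{Desc}(y')\subseteq\mathsf{Desc}(y)$, so neither rank of $y'$ exceeds the corresponding rank of $y$. By the choice of $y$, both ranks are equal. Lemma 8 gives $x(\bar u,y')=x$ and $x(\bar v,y')=x'$. Thus $y'\in\mathsf{CA}(x,x')$, which forces $y'=w$. So $w$ is lowest in $S$.

Because $\lceil k/2\rceil\ge2$, every product above has dimensions at most $O(n^{\lceil k/2\rceil})\times n\times n^{\lfloor k/2\rfloor}$. This proves the general bound. The numerical bounds follow from $\omega(2,1,1)=\omega(1,2,1)\le25/8$ and $\omega(1,\frac12,1)=2$ [19, Corollary 1.2]. For $k\ge4$, split each product into $O(n^{k-4})$ products of dimensions $n^2\times n\times n^2$. ∎

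For $k=2$, the only step that is too slow is the call to Lemma 9, whose output has size up to $n^3$. We will replace it by many calls on smaller sets.

## 5 Decomposing the Ancestor Sets

In this section we construct the sets on which Lemma 9 will be run, together with the coloring that leads each pair to one of them.

**Theorem 10.** *In $\tilde O(M(n))$ time we can compute*

- *vertex sets $X_0\supseteq X_1\supseteq\dots\supseteq X_\ell$,*
- *lists $\mathcal C_0,\dots,\mathcal C_\ell$ of vertex sets, called cells, and*
- *for every $u\in V$ and $y\in\mathsf{Anc}(u)$, a level $\mathrm{lev}(u,y)\in\{0,\dots,\ell\}$, a color $\mathrm{col}(u,y)$, a vertex $\mathrm{proxy}(u,y)$, and a pointer to a cell $\mathrm{cell}(u,y)$,*

*such that the following hold.*

**(a)** *$|X_i|=\tilde O(n/2^i)$. Every cell of $\mathcal C_i$ has fewer than $2^{i+1}$ vertices, and $\sum_{C\in\mathcal C_i}|C|=\tilde O(n^2/2^i)$.*

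**(b)** *If $\mathrm{lev}(u,y)=i$, then $\mathrm{proxy}(u,y)\in X_i$ and $\mathrm{cell}(u,y)\in\mathcal C_i$. Moreover,*
$$y\leadsto\mathrm{proxy}(u,y)\leadsto u\qquad\text{and}\qquad y\in\mathrm{cell}(u,y)\subseteq\mathsf{Anc}(u).$$

**(c)** *There are $\tilde O(1)$ colors in total. They are triples of integers, ordered lexicographically, and the first entry of $\mathrm{col}(u,y)$ is $\mathrm{lev}(u,y)$.*

**(d)** *If $y\leadsto y'\leadsto u$, then $\mathrm{col}(u,y')\le\mathrm{col}(u,y)$. If these colors are equal, then $\mathrm{proxy}(u,y')=\mathrm{proxy}(u,y)$ and $\mathrm{cell}(u,y')=\mathrm{cell}(u,y)$.*

We regard different list entries as different cells, even if they contain the same vertices.

*Proof.* For $y\leadsto u$, define the *interval* $I(u,y)=\mathsf{Anc}(u)\cap\mathsf{Desc}(y)$. The intervals are the witness sets of an $(n,n,n)$-system.

**Levels.** Apply Lemma 7 to this system. Let $X_i$ be the union of all $R\in\mathcal R$ with $|R|\le\lambda n/2^i$. These sets are nested, $|X_i|=\tilde O(n/2^i)$, and $X_i$ meets every interval with at least $2^i$ vertices. In particular, $X_0$ meets every interval.

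Let $\mathrm{lev}(u,y)$ be the largest $i\le\ell$ such that $I(u,y)$ meets $X_i$. All levels are computed by $\ell+1$ Boolean products. We have
$$|I(u,y)|<2^{\mathrm{lev}(u,y)+1}.\tag{2}$$
For level $i<\ell$, this holds because the interval misses $X_{i+1}$. For level $\ell$, it holds because $n\le2^\ell$. Also, if one interval is contained in another, its level is at most the level of the other.

**Proxies.** For each $i$, apply Lemma 8 to the system whose intersections are
$$(\mathsf{Anc}(u)\cap X_i)\cap\mathsf{Desc}(y),\qquad u,y\in V.$$
If $\mathrm{lev}(u,y)=i$, then $I(u,y)\cap X_i$ is a witness set of the $i$th system. Let $\mathrm{proxy}(u,y)$ be its representative, and let $r(u,y)$ be its rank. The statements about proxies in (b) are immediate.

**Cells.** For each $i$ and each $x\in X_i$, let
$$F_{i,x}=\{y\in\mathsf{Anc}(x):\mathrm{lev}(x,y)\le i\}.$$
For each $i$, apply Lemma 8 to the system whose intersections are
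$$F_{i,x}\cap\mathsf{Anc}(y),\qquad x\in X_i,\ y\in V.$$
If $y\in F_{i,x}$, this intersection contains $y$. Denote its representative by $\mathrm{top}_i(x,y)$ and its rank by $r'_i(x,y)$.

Partition $F_{i,x}$ according to the value of $\mathrm{top}_i(x,\cdot)$. The list $\mathcal C_i$ consists of the parts of these partitions, over all $x\in X_i$. Its total size is at most $n|X_i|=\tilde O(n^2/2^i)$.

Consider the part of $F_{i,x}$ on which $\mathrm{top}_i(x,\cdot)$ equals $z$. Each of its vertices $y$ satisfies $z\leadsto y\leadsto x$, so the part is contained in $I(x,z)$. Since $z\in F_{i,x}$, inequality (2) gives $|I(x,z)|<2^{i+1}$. This completes the proof of (a).

Now let $y\leadsto u$, and put $i=\mathrm{lev}(u,y)$ and $x=\mathrm{proxy}(u,y)$. As $y\leadsto x\leadsto u$, we have $I(x,y)\subseteq I(u,y)$. Hence $\mathrm{lev}(x,y)\le i$, that is, $y\in F_{i,x}$. Define $\mathrm{cell}(u,y)$ to be the part of $F_{i,x}$ containing $y$. It lies in $\mathsf{Anc}(x)\subseteq\mathsf{Anc}(u)$, which completes the proof of (b).

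**Colors.** With $i$ and $x$ as in the last paragraph, set
$$\mathrm{col}(u,y)=\big(i,\ r(u,y),\ -r'_i(x,y)\big).$$
Each entry takes $\tilde O(1)$ values, so (c) holds.

To prove (d), let $y\leadsto y'\leadsto u$. We compare the two colors entry by entry.

1. We have $I(u,y')\subseteq I(u,y)$, so $\mathrm{lev}(u,y')\le\mathrm{lev}(u,y)$. If the inequality is strict, we are done. Otherwise call the common level $i$.
2. We have $I(u,y')\cap X_i\subseteq I(u,y)\cap X_i$, so $r(u,y')\le r(u,y)$ by Lemma 8. If the inequality is strict, we are done. Otherwise the two proxies are the same vertex $x$, and $y,y'\in F_{i,x}$.
3. We have $F_{i,x}\cap\mathsf{Anc}(y)\subseteq F_{i,x}\cap\mathsf{Anc}(y')$, so $-r'_i(x,y')\le-r'_i(x,y)$ by Lemma 8. If the inequality is strict, we are done. Otherwise the colors are equal and $\mathrm{top}_i(x,y')=\mathrm{top}_i(x,y)$, so the two cells are the same.

The construction makes $O(\log n)$ calls to Lemmas 7 and 8, on systems with all dimensions at most $n$. The remaining work is $O(\log n)$ Boolean products and $\tilde O(n^2)$ further operations. ∎

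## 6 An Algorithm for AP-LCA

We now prove a statement that covers both settings of Section 2.3. Theorems 1 and 2 follow from it at the end of the section.

**Theorem 11.** *AP-LCA can be solved in $\tilde O(M(n))$ time.*

*Proof.* Compute the decomposition of Theorem 10. For a color $\gamma$, write
$$A_\gamma(u)=\{y\in\mathsf{Anc}(u):\mathrm{col}(u,y)=\gamma\}.$$
The algorithm has four steps, each carried out for all pairs at once.

**Step 1: Choose a color and an orientation.** Use one Boolean product per color to find, for each ordered pair $(u,v)$, the least color $\gamma(u,v)$ such that $A_{\gamma(u,v)}(u)$ meets $\mathsf{Anc}(v)$. If there is none, report that $u$ and $v$ have no common ancestor. Otherwise let $i(u,v)$ be the first entry of $\gamma(u,v)$. By (c),
$$i(u,v)=\min_{y\in\mathsf{CA}(u,v)}\mathrm{lev}(u,y).\tag{3}$$

Call $(u,v)$ *active* if it has a common ancestor and $i(u,v)\le i(v,u)$. Whenever $\mathsf{CA}(u,v)\neq\emptyset$, at least one of $(u,v)$ and $(v,u)$ is active. So it suffices to handle the active pairs.

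**Step 2: Isolate a common ancestor.** For each color $\gamma$, apply Lemma 7 to the intersections $A_\gamma(u)\cap\mathsf{Anc}(v)$, obtaining a list $\mathcal R_\gamma$. For each active pair $(u,v)$, put $\gamma=\gamma(u,v)$, and choose $R\in\mathcal R_\gamma$ and $z\in V$ with
$$A_\gamma(u)\cap R\cap\mathsf{Anc}(v)=\{z\}.\tag{4}$$

**Step 3: Choose a proxy for $v$.** For each active pair, find a vertex
$$y\in\mathsf{CA}(u,v)\cap\mathsf{Desc}(z)\quad\text{minimizing}\quad\mathrm{col}(v,y).$$
The set is nonempty, since it contains $z$. The *request* of the pair is $(C,x)$, where
$$C=\mathrm{cell}(u,z)\qquad\text{and}\qquad x=\mathrm{proxy}(v,y).$$

**Step 4: Descend inside the cells.** Sort the requests and remove duplicates. For each requested cell $C$, apply Lemma 9 once, to all the sets $C\cap\mathsf{Anc}(x)$ such that $(C,x)$ is a request. For each active pair, output $\mathrm{low}(C\cap\mathsf{Anc}(x),y)$, using that pair's $C$, $x$ and $y$.

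We first prove correctness.

**Claim 12.** *For every active pair $(u,v)$,*
$$\mathsf{CA}(u,v)\cap\mathsf{Desc}(y)\ \subseteq\ C\cap\mathsf{Anc}(x)\ \subseteq\ \mathsf{CA}(u,v).$$
*Consequently, the output is defined and is an LCA of $u$ and $v$.*

*Proof.* The second inclusion holds because $C\subseteq\mathsf{Anc}(u)$ and $x\leadsto v$, by (b).

For the first inclusion, let $y'\in\mathsf{CA}(u,v)\cap\mathsf{Desc}(y)$. Then $z\leadsto y'\leadsto u$, so (d) gives $\mathrm{col}(u,y')\le\mathrm{col}(u,z)=\gamma(u,v)$. Since $\gamma(u,v)$ is the least color of a common ancestor, equality holds. By (b) and (d),
$$y'\in\mathrm{cell}(u,y')=\mathrm{cell}(u,z)=C.$$

Similarly, $y\leadsto y'\leadsto v$ gives $\mathrm{col}(v,y')\le\mathrm{col}(v,y)$. The vertex $y'$ belongs to the set over which Step 3 minimizes, so equality holds here too. By (d), $\mathrm{proxy}(v,y')=x$, and so $y'\leadsto x$ by (b). This proves the first inclusion.

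In particular $y\in C\cap\mathsf{Anc}(x)$, so $w=\mathrm{low}(C\cap\mathsf{Anc}(x),y)$ is defined. By the second inclusion, $w\in\mathsf{CA}(u,v)$. Any common ancestor reachable from $w$ is also reachable from $y$, and therefore lies in $C\cap\mathsf{Anc}(x)$. As $w$ is lowest in that set, such a common ancestor equals $w$. ◁

We turn to the running time. Steps 1 and 2 take $\tilde O(M(n))$ time, because there are $\tilde O(1)$ colors. Step 3 involves three vertices $u,v,z$, but isolation lets us eliminate $z$.

**Claim 13.** *Step 3 can be performed in $\tilde O(M(n))$ time.*

*Proof.* For each color $\gamma$ and each $R\in\mathcal R_\gamma$, one Boolean product computes, for all $u$, the set
$$D_{\gamma,R}(u)=\{w\in\mathsf{Anc}(u):\ A_\gamma(u)\cap R\cap\mathsf{Anc}(w)\ne\emptyset\}.$$
If the active pair $(u,v)$ chose $\gamma$, $R$ and $z$ in Step 2, then
$$D_{\gamma,R}(u)\cap\mathsf{Anc}(v)=\mathsf{CA}(u,v)\cap\mathsf{Desc}(z).$$
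The right side is contained in the left because $z\in A_\gamma(u)\cap R$. Conversely, a vertex $w$ on the left is a common ancestor of $u$ and $v$, and it has an ancestor $z'\in A_\gamma(u)\cap R$. Then $z'\leadsto w\leadsto v$, so $z'=z$ by (4).

For each $\gamma$, each $R\in\mathcal R_\gamma$ and each color $\beta$, use Lemma 8 to find an element of every nonempty intersection $D_{\gamma,R}(u)\cap A_\beta(v)$. This takes $\tilde O(1)$ calls on $(n,n,n)$-systems. Each active pair uses its own $\gamma$ and $R$, and takes as $y$ the element found for the least possible $\beta$. ◁

The same isolation limits the number of distinct requests. This is also where the orientation from Step 1 is used.

**Claim 14.** *For each $i$, there are $\tilde O(n^2/2^i)$ distinct requests $(C,x)$ with $C\in\mathcal C_i$.*

*Proof.* Suppose the active pair $(u,v)$ makes such a request, with choices $\gamma,R,z,y$. By (b) and (c), $i=\mathrm{lev}(u,z)=i(u,v)$. Applying (3) to $(v,u)$ gives
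$$\mathrm{lev}(v,y)\ge i(v,u)\ge i(u,v)=i.$$
Thus $x\in X_{\mathrm{lev}(v,y)}\subseteq X_i$.

Next, $z\leadsto y\leadsto x\leadsto v$, so $z\in\mathsf{Anc}(x)\subseteq\mathsf{Anc}(v)$. Together with (4), this gives
$$A_\gamma(u)\cap R\cap\mathsf{Anc}(x)=\{z\}.$$
The left side does not involve $v$. Hence the tuple $(u,\gamma,R,x)$ determines $z$, and with it the request $(\mathrm{cell}(u,z),x)$. There are $n$ choices of $u$, $\tilde O(1)$ choices of $(\gamma,R)$, and $|X_i|=\tilde O(n/2^i)$ choices of $x$. ◁

Let $h_C$ be the number of distinct requests with cell $C$. Sorting the requests takes $\tilde O(n^2)$ time. The matrices needed for $C$ can be read from the transitive closure in $O((h_C+|C|)|C|)$ time. By Lemma 9 and (1), the total time spent on the cells of $\mathcal C_i$ is
$$\tilde O\Big(\sum_{C\in\mathcal C_i}(h_C+|C|)\cdot|C|\cdot\frac{M(n)}{n^2}\Big).$$
By (a), every cell in this sum has $|C|<2^{i+1}$. By (a) and Claim 14, $\sum_{C\in\mathcal C_i}(h_C+|C|)=\tilde O(n^2/2^i)$. So this time is
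$$\tilde O\Big(\frac{n^2}{2^i}\cdot2^{i+1}\cdot\frac{M(n)}{n^2}\Big)=\tilde O(M(n)).$$
Summing over the $\ell+1$ levels proves the theorem. ∎

*Proof of Theorem 1.* Apply Theorem 11 in the integer setting, with $M(m)=O(m^{\omega+\varepsilon})$. ∎

*Proof of Theorem 2.* Apply Theorem 11 in the Boolean setting, with $M=T$. There are polynomially many randomized calls, so all of them succeed with high probability.

Now suppose the BMM algorithm never errs. In each call to Lemma 7, we can check whether every witness set $W$ has some $R\in\mathcal R$ with $|W\cap R|=1$, and resample if not. The only unchecked guarantee is the bound on $|R|$. It is needed only for (2) and the resulting bound on cell sizes: the levels are defined regardless, since $X_0$ contains every $R\in\mathcal R$. Cell sizes affect only the running time, so the output is always correct. ∎

**Remark 15.** The algorithm never tests whether a prescribed vertex is an LCA. Claim 12 depends on starting from a common ancestor of least color, and Claim 14 depends on choosing that ancestor by isolation. Neither choice is available when candidates are part of the input. This is why the method does not apply to the verification problem that [15] shows to be as hard as Max-Witness.

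## 7 Open problems

The following questions remain.

1. Can two or three LCAs per pair be listed in $\tilde O(n^\omega)$ time? The pairs with at least two or at least three LCAs can be recognized within this bound [14, 15]. To extend our algorithm, one would have to exclude the ancestors of an LCA already found, and these depend on both $u$ and $v$.
2. Is there a deterministic reduction from AP-LCA to BMM with polylogarithmic overhead? We use integer products only in Lemma 7.
3. Can the polylogarithmic factor in Theorem 1 be reduced to a constant, as it can for transitive closure?

## References

[1] H. Aït-Kaci, R. Boyer, P. Lincoln and R. Nasr. Efficient implementation of lattice operations. *ACM Trans. Program. Lang. Syst.* 11(1), 1989.

[2] N. Alon, O. Goldreich, J. Håstad and R. Peralta. Simple constructions of almost $k$-wise independent random variables. *Random Structures & Algorithms* 3(3), 1992.

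[3] N. Alon and M. Naor. Derandomization, witnesses for Boolean matrix multiplication and construction of perfect hash functions. *Algorithmica* 16, 1996.

[4] M. A. Bender, M. Farach-Colton, G. Pemmasani, S. Skiena and P. Sumazin. Lowest common ancestors in trees and directed acyclic graphs. *J. Algorithms* 57(2), 2005. The results on DAGs first appeared in SODA 2001.

[5] E. Cohen. Size-estimation framework with applications to transitive closure and reachability. *J. Comput. Syst. Sci.* 55(3), 1997.

[6] A. Czumaj, M. Kowaluk and A. Lingas. Faster algorithms for finding lowest common ancestors in directed acyclic graphs. *Theoret. Comput. Sci.* 380, 2007.

[7] S. Eckhardt, A. M. Mühling and J. Nowak. Fast lowest common ancestor computations in dags. ESA 2007.

[8] J. Fischer and D. H. Huson. New common ancestor problems in trees and directed acyclic graphs. *Inf. Process. Lett.* 110, 2010.

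[9] L. Fleischer, B. Hendrickson and A. Pınar. On identifying strongly connected components in parallel. IPDPS Workshops 2000.

[10] F. Grandoni, G. F. Italiano, A. Łukasiewicz, N. Parotsidis and P. Uznański. All-pairs LCA in DAGs: Breaking through the $O(n^{2.5})$ barrier. SODA 2021. arXiv:2007.08914.

[11] D. Harel and R. E. Tarjan. Fast algorithms for finding nearest common ancestors. *SIAM J. Comput.* 13(2), 1984.

[12] E. Hengirmen and H. Yıldız. New parameterized upper bounds for all-pairs shortest path and lowest common ancestor in DAGs. arXiv:2611.37835, 2026.

[13] M. Kowaluk and A. Lingas. LCA queries in directed acyclic graphs. ICALP 2005.

[14] M. Kowaluk and A. Lingas. Unique lowest common ancestors in dags are almost as easy as matrix multiplication. ESA 2007.

[15] S. Mathialagan, V. Vassilevska Williams and Y. Xu. Listing, verifying and counting lowest common ancestors in DAGs: Algorithms and fine-grained lower bounds. ICALP 2022. arXiv:2204.10932.

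[16] J. Naor and M. Naor. Small-bias probability spaces: Efficient constructions and applications. *SIAM J. Comput.* 22(4), 1993.

[17] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, October 2026.

[18] R. Seidel. On the all-pairs-shortest-path problem in unweighted undirected graphs. *J. Comput. Syst. Sci.* 51(3), 1995.

[19] P. Uznański. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

[20] R. Yuster. All-pairs disjoint paths from a common ancestor in $\tilde O(n^\omega)$ time. *Theoret. Comput. Sci.* 396, 2008.
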